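\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{On the Morita and derived equivalence classes of tame blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, without using the classification of finite simple groups, that a tame block over a complete discrete valuation ring is determined up to derived equivalence by its fusion system, and up to Morita equivalence by its reduction to the residue field. If it has two simple modules, then its fusion system and Cartan matrix determine its Morita equivalence class. Together with a result of Macgregor, this shows that every block with quaternion defect groups is Morita equivalent to a principal block, and gives an irredundant list of these blocks.
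\end{abstract}

\maketitle

\section{Introduction.}

The tame blocks of finite groups are the $2$-blocks whose defect groups are dihedral (Klein four groups included), semidihedral or generalised quaternion. Over an algebraically closed field, Erdmann \cite{Er90} sorted their basic algebras into families, and Holm \cite{Ho97,Ho99} found the derived equivalences between these families. This left two problems. The relations for blocks with two simple modules contain an unknown socle scalar, and it was not known how many blocks over a valuation ring can have the same reduction.

Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry \cite{EEKLS} recently studied the quaternion case using the classification of finite simple groups. They showed that the Morita--Frobenius number is $1$, that the socle scalar is $0$ or $1$, and that every such block is Morita equivalent either to a principal block or to a block of one of five exceptional groups. They left open whether the exceptions are needed, which blocks in their list are Morita equivalent, and the semidihedral case over a valuation ring. Proofs of Donovan's conjecture in general have since been announced in \cite{OAI}. These are finiteness statements and do not identify the classes.

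In this paper we show that the scalar is unique in each family and that the lift is unique, for all tame blocks. Let $\CO$ be a complete discrete valuation ring of characteristic zero whose residue field $k$ is algebraically closed of characteristic $2$. For a block $B$ of a finite group algebra over $\CO$, write $kB=k\otimes_\CO B$, and let $\ell(B)$ be the number of simple $kB$-modules. Equivalences are linear over the coefficient ring.

\begin{Theorem}\label{Main}
Let $B$ and $B'$ be tame blocks of finite group algebras over $\CO$.
\begin{enumerate}[(i)]
\item The following are equivalent: $B$ and $B'$ have isomorphic fusion systems; $B$ and $B'$ are derived equivalent; $kB$ and $kB'$ are derived equivalent.
\item $B$ and $B'$ are Morita equivalent if and only if $kB$ and $kB'$ are.
\item If $\ell(B)=2$, then $B$ and $B'$ are Morita equivalent if and only if they have isomorphic fusion systems and, up to ordering, the same Cartan matrix.
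\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{MF}
Every tame block over the ring of Witt vectors $W(k)$ has Morita--Frobenius number $1$, and Donovan's conjecture holds for tame blocks over $\CO$.
\end{Corollary}

Neither proof uses the classification of finite simple groups, so this also gives a classification-free proof of \cite[Thm.~1.1]{EEKLS}. For quaternion defect groups we obtain a complete list. As in \cite{EEKLS}, we write $2.\PGL_2(q)$ for the double cover with quaternion Sylow $2$-subgroups.

\begin{Corollary}\label{List}
A block over $\CO$ with defect groups $Q_{2^n}$, $n\geq3$, is Morita equivalent to the principal block of exactly one of the following groups, where in each line $q$ is any fixed odd prime power with the stated property.
\begin{enumerate}
\item $Q_{2^n}$.
\item $\SL_2(q)$ with $(q-1)_2=2^{n-1}$.
\item $\SL_2(q)$ with $(q+1)_2=2^{n-1}$.
\item $2.\PGL_2(q)$ with $(q-1)_2=2^{n-2}$, if $n\geq4$.
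\item $2.\PGL_2(q)$ with $(q+1)_2=2^{n-2}$, if $n\geq4$.
\item $2.A_7$, if $n=4$.
\end{enumerate}
\end{Corollary}

Here the classification of finite simple groups enters only through Macgregor's theorem \cite{Mac} that the family containing (6) has no blocks for $n\geq5$. We also compute socle scalars, in the notation of Section~\ref{sec:background}. For dihedral blocks the scalar is $0$ by \cite{Ei12}.

\begin{Theorem}\label{Scalars}
Let $B$ be a tame block of defect $n$ with $\ell(B)=2$, and put $t=2^{n-2}$.
\begin{enumerate}[(i)]
\item If the defect groups are quaternion, then $kB$ is Morita equivalent to $Q(2A)^{t}(1)$ or to $Q(2B)_1^{2,t}(1)$.
\item If the defect groups are semidihedral, then $kB$ is derived equivalent to $SD(2B)_1^{1,t}(1)$ or to $SD(2B)_2^{2,t}(0)$, and not to either algebra with the other scalar.
\end{enumerate}
\end{Theorem}

Theorem~\ref{Main} was known for Klein four defect groups \cite{Li94}, and for quaternion defect groups with three simple modules \cite{Ei16}. Lifts with a prescribed centre were shown to be unique by Eisele for dihedral blocks (\cite{Ei12} and his thesis), and by Lange for semidihedral blocks with three simple modules; see \cite[Rem.~3.7]{EEKLS}. The main new cases are the quaternion and semidihedral blocks with two simple modules. We treat the other cases as well, since little extra work is needed.

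Our strategy of lifting a derived equivalence and then proving uniqueness for one convenient order is Eisele's \cite{Ei12,Ei16}. The additional invariant we use is the squaring map on the commutator quotient. Over $k$ this is the map behind K\"ulshammer's ideals, whose derived invariance is due to Zimmermann \cite{Zi07} and which were applied to socle scalars in \cite{HZ}. We consider it on the lattice spanned by the generalised decomposition numbers. There it can be read off from the fusion system, and together with the lattice it determines the order.

We do not determine source algebras, so Puig's conjecture for tame blocks is not settled here; for principal quaternion blocks and for dihedral blocks of maximal defect see \cite{KL,KLTY}. Nor do we decide which of Erdmann's semidihedral families contain blocks.

Section~\ref{sec:general} introduces the lattice and the squaring map, and Section~\ref{sec:background} recalls what we need about tame blocks. Both invariants are computed in Section~\ref{sec:lattice}, and the uniqueness theorem is proved in Section~\ref{sec:unique}. Section~\ref{sec:scalars} deals with the socle scalars, and the results above are deduced in Section~\ref{sec:proofs}.

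\section{Generalities.}\label{sec:general}

The ring $\CO$ contains $W(k)$, and blocks over $\CO$ arise from blocks over $W(k)$ by extension of scalars. Equivalences pass from $W(k)$ to $\CO$ and from $\CO$ to $k$. We may therefore assume from now on that $\CO=W(k)$. Let $K$ be its field of fractions and $\bar K$ an algebraic closure.

\subsection{Trace lattices}

An \emph{order} is an $\CO$-algebra $\Lambda$, free of finite rank, such that $K\otimes\Lambda$ is semisimple. Let $I=\Irr(\Lambda)$ be the set of characters of the simple $\bar K\otimes\Lambda$-modules. We regard $\bar K^I$ as a ring with coordinatewise operations, and write $\chi$ also for the basis vector at $\chi\in I$. The central characters embed $Z(\Lambda)$ in $\bar K^I$. Put
\[
\tr(a)=(\chi(a))_{\chi\in I}\quad(a\in\Lambda),\qquad L(\Lambda)=\tr(\Lambda).
\]
If $\Lambda$ is basic, with orthogonal primitive idempotents $e_i$, then the vectors $p_i=\tr(e_i)$ are the columns of its decomposition matrix. If all entries of $p_i$ are at most $1$, then $\tr$ is injective and multiplicative on $e_i\Lambda e_i$.

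\begin{Lemma}\label{lem:lattice}
Let $\Lambda$ be a basic order derived equivalent to a block $B$, and put $L=L(\Lambda)$.
\begin{enumerate}[(i)]
\item There is a bijection with signs between $\Irr(\Lambda)$ and $\Irr(B)$ which identifies $L$ with $L(B)$, and identifies the $\ZZ$-spans of the columns of the two decomposition matrices.
\item The rule $\tr(a)\mapsto\tr(a^2)$ defines an additive map $\Phi$ on $L/2L$, and this map is the same for $\Lambda$ and for $B$.
\item $\Lambda$ has a symmetrising form $s=\sum_\chi\sigma_\chi\chi$, with all $\sigma_\chi\neq0$. Viewed as a linear form on $\bar K^I$, it maps $L$ into $\CO$. The lattices $e_i\Lambda e_j$ and $e_j\Lambda e_i$ are dual to each other under $s$.
\item $Z(\Lambda)$ is local, maps onto $Z(k\otimes\Lambda)$, and equals $\{\zeta\in\bar K^I:\zeta L\subseteq L\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $B/[B,B]$ is $\CO$-free, $\tr$ identifies it with $L(B)$. Squaring induces an additive map on $B/([B,B]+2B)$, so $\Phi$ is defined for $B$.

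Let $T$ be a tilting complex over $B$ with endomorphism ring $\Lambda$. Tensoring $T$ with a simple $\bar K\otimes B$-module gives a simple $\bar K\otimes\Lambda$-module placed in a single degree. This defines the bijection and the signs. If $a\in\Lambda$ is represented by the chain map $(a^i)$, then $\tr(a)$ corresponds to $\sum_i(-1)^i\tr(a^i)$, where $\tr(a^i)\in L(B)$ is computed from a matrix over $B$ representing $a^i$. Hence $L\subseteq L(B)$, and the inverse equivalence gives equality. Applying the same argument to the classes of projective modules completes (i). As $a^2$ is represented by $((a^i)^2)$ and signs do not matter modulo $2$, we obtain (ii).

The order $\Lambda$ is symmetric by \cite{Zi99}, which gives (iii). The centres of $\Lambda$ and $B$ are isomorphic, as are those of $k\otimes\Lambda$ and $kB$. This gives the first two claims in (iv), the second by comparing dimensions. If $\zeta L\subseteq L$, then $\zeta\tr(1)\in L$, so $\zeta\in K\otimes Z(\Lambda)$. Moreover $s(\zeta\Lambda)\subseteq\CO$, so $\zeta\in\Lambda$. The converse is clear.
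\end{proof}

\begin{Lemma}\label{lem:words}
Let $\Lambda,\Lambda'$ be orders with $\Irr(\Lambda)$ and $\Irr(\Lambda')$ identified in such a way that they have the same centre $Z$. Suppose that families $(a_r)$ and $(a_r')$ generate $\Lambda$ and $\Lambda'$ as $Z$-algebras, and that every word in the $a_r$ has the same trace as the corresponding word in the $a_r'$. Then $a_r\mapsto a_r'$ extends to an isomorphism.
\end{Lemma}

\begin{proof}
By semisimplicity, a $Z$-linear combination of words is zero if and only if its product with every word has trace zero. So the two families satisfy the same relations.
\end{proof}

\subsection{Generalised decomposition numbers}

Let $B$ be a block of $\CO G$, let $(u,b_u)$ be a $B$-Brauer element, and let $\varphi$ be an irreducible Brauer character of $b_u$. By Puig's formula \cite[\S43]{Th}, the associated column of generalised decomposition numbers is $d^u_\varphi=\tr(uj)$. Here $j$ is a primitive idempotent of $B^{\langle u\rangle}$ such that $\Br_{\langle u\rangle}(j)$ belongs to $\varphi$. If instead $\Br_{\langle u\rangle}(j)=0$, then $\tr(uj)=0$. We write $d^u$ when $\ell(b_u)=1$.

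\begin{Lemma}\label{lem:square}
The columns of the generalised decomposition matrix form an $\CO$-basis of $L(B)$. The class $\Phi(d^u_\varphi)$ is represented by a $\ZZ$-linear combination of the columns belonging to $(u^2,b_{u^2})$ which is congruent to $d^u_\varphi$, entry by entry, modulo the maximal ideal of the valuation ring of $\bar K$.
\end{Lemma}

\begin{proof}
The columns are linearly independent and lie in $L(B)$. They span it by Brauer's second main theorem, since Brauer characters take values in $\CO$. We have $(uj)^2=u^2j$, and decomposing $j$ in $B^{\langle u^2\rangle}$ expresses $\tr(u^2j)$ in terms of the columns belonging to $(u^2,b_{u^2})$. Both $\chi(uj)$ and $\chi(u^2j)$ are sums of $\chi(j)$ roots of unity of $2$-power order, which gives the congruence.
\end{proof}

\subsection{Tilting complexes}

We use the following two results.
\begin{enumerate}
\item[(T1)] If $\Lambda$ is an order, then every tilting complex over $k\otimes\Lambda$ lifts to a tilting complex over $\Lambda$, uniquely up to isomorphism. The endomorphism ring of the lift is an order which reduces to the endomorphism ring of the given complex \cite{Ri}.
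\item[(T2)] If $B$ is a tame block, then every basic tilting complex over $kB$ is obtained from a basic progenerator by a sequence of left and right mutations at indecomposable summands \cite[\S1]{EJR}.
\end{enumerate}

\section{Background on tame blocks}\label{sec:background}

In Sections \ref{sec:background}--\ref{sec:scalars}, $B$ is a non-nilpotent tame block of $\CO G$ with non-abelian defect group $P$ of order $2^n=4t$ and fusion system $\CF$. Let $C=\langle x\rangle$ be a cyclic subgroup of index $2$ in $P$, let $z$ be its involution, and put $Y=C\setminus\langle z\rangle$.

\subsection{Local structure}

The following facts are due to Brauer \cite{Br} and Olsson \cite{Ol}; see also \cite[Chs.~1 and 8]{Sa}. The set $P\setminus C$ consists of two $P$-classes, and $\CF$ is determined by which of them are fused into $C$. Exactly $\ell(B)-1$ of them are, and $\ell(B)\in\{2,3\}$. Let $m$ be the number of fused classes which consist of elements of order $4$. Then $P$, $\ell(B)$ and $m$ determine $\CF$ up to isomorphism. If $\ell(B)=2$ and $m=1$, then $t\geq4$.
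\begin{enumerate}
\item[(L1)] $B$ has $t+3+m$ irreducible characters, of which exactly four have height zero.
\item[(L2)] The classes of Brauer elements are represented by $(1,B)$, by $(z,b_z)$, by $(u,b_u)$ with $u$ running over the $t-1$ classes of $P$ in $Y$, and, if $\ell(B)=2$, by one pair $(y,b_y)$ with $y\notin C$. The blocks $b_u$, $u\in Y$, are nilpotent with defect group $C$. The block $b_y$ is nilpotent with defect group of order $4$. The block $b_z$ has $1+m$ simple modules and Cartan determinant $2^m\cdot4t$.
\end{enumerate}
For the last assertion, note that the Cartan matrix of $b_z$ is twice that of a dihedral block with Cartan determinant $2t$.

Columns belonging to different Brauer elements are orthogonal for the standard Hermitian form, and those belonging to $(u,b_u)$ have the Cartan matrix of $b_u$ as their Gram matrix. We also need the standard facts on contributions \cite[Ch.~1]{Sa}.
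\begin{enumerate}
\item[(L3)] A character $\chi$ has height zero if and only if $4t$ times the squared length of its projection onto the span of the ordinary decomposition columns is odd. In that case $d^u_\chi$ is a unit whenever $\ell(b_u)=1$. For every $\chi$, some column belonging to $(z,b_z)$ has a non-zero entry at $\chi$.
\end{enumerate}

\subsection{Standard algebras}

We call the following algebras \emph{standard}. Their vertices are labelled once and for all. A list of the relations can be found in \cite[\S2]{ZZ}.

For $\ell(B)=2$ the quiver $2B$ has vertices $0,1$, loops $\alpha$ at $0$ and $\eta$ at $1$, and arrows $\beta\colon0\to1$ and $\gamma\colon1\to0$. Put $\kappa=\beta\gamma$, and let $c\in k$.

If $m=0$, the algebras are $D(2B)^{1,t}(c)$, with $c'=0$, and $SD(2B)_1^{1,t}(c)$, with $c'=1$, where
\[
\gamma\beta=\beta\eta=\eta\gamma=0,\quad \alpha\kappa=\kappa\alpha,\quad \eta^t=\gamma\alpha\beta,\quad \alpha^2=c'\kappa+c\,\alpha\kappa .
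\]
Here $e_0Ae_0$ has basis $e_0,\alpha,\kappa,\alpha\kappa$, while $e_1Ae_1=k[\eta]/(\eta^{t+1})$ and $\dim e_0Ae_1=2$.

If $m=1$, the algebras are $SD(2B)_2^{2,t}(c)$, with $c'=0$, and $Q(2B)_1^{2,t}(c)$, with $c'=1$, where
\begin{gather*}
\gamma\beta=\eta^{t-1},\quad \beta\eta=\alpha\kappa\alpha\beta,\quad \eta\gamma=\gamma\alpha\kappa\alpha,\quad \alpha^2=c'\kappa\alpha\kappa+c(\alpha\kappa)^2,\\
\alpha^2\beta=\gamma\alpha^2=\beta\eta^2=\eta^2\gamma=0 .
\end{gather*}
Here we have the bases
\begin{align*}
e_0Ae_0&:\ e_0,\ \alpha,\ \kappa,\ \alpha\kappa,\ \kappa\alpha,\ \alpha\kappa\alpha,\ \kappa\alpha\kappa,\ (\alpha\kappa)^2=(\kappa\alpha)^2,\\
e_0Ae_1&:\ \beta,\ \alpha\beta,\ \kappa\alpha\beta,\ \alpha\kappa\alpha\beta,\\
e_1Ae_1&:\ e_1,\ \eta,\ \dots,\ \eta^t,\ \gamma\alpha\beta .
\end{align*}
The relations give $\kappa^2=0$, $\eta^{t+1}=\eta\cdot\gamma\alpha\beta=0$ and $(\gamma\alpha\beta)^2=\eta^t$, and they show that $\eta+\alpha\kappa\alpha$ is central.

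For $\ell(B)=3$ and $m=0,1,2$ the algebras are $D(3K)^{t,1,1}$, $SD(3K)^{t,2,1}$ and $Q(3K)^{t,2,2}$ respectively. They contain no scalars. They have vertices $1,2,3$, generators $a_{ij}\in e_iAe_j$ for $i\neq j$, and weights $w_{ij}=w_{ji}$ with $w_{23}=t$, $w_{12},w_{13}\in\{1,2\}$ and $w_{12}+w_{13}=2+m$. We need only the following consequences of the relations, where $\{i,j,l\}=\{1,2,3\}$.
\begin{enumerate}
\item[(K1)] $\dim e_iAe_j=w_{ij}$ and $\dim e_iAe_i=w_{ij}+w_{il}$. The elements $a_{ij}a_{ji}+a_{ji}a_{ij}$ are central, $e_iAe_j=Z(A)a_{ij}$, and $e_iAe_i=Z(A)e_i$.
\item[(K2)] If $m=0$, then $a_{12}a_{23}a_{31}=a_{13}a_{32}a_{21}=0$. If $m>0$, then at least one of these products is non-zero.
\end{enumerate}

\begin{Proposition}[Erdmann \cite{Er90}, Holm \cite{Ho97,Ho99}]\label{prop:EH}
\leavevmode
\begin{enumerate}[(i)]
\item $kB$ is derived equivalent to a standard algebra of the type given by $P$, $\ell(B)$ and $m$.
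\item If $\ell(B)=2$, then the basic algebra of $kB$ is either standard, or has the quiver $2A$ obtained by deleting $\eta$ and has off-diagonal Cartan invariant $2t$. In the second case, let $P_0,P_1$ be the indecomposable projective modules. The mutation $(P_1^2\to P_0)\oplus P_1$ of $P_0\oplus P_1$ then has a standard endomorphism algebra, in which $P_1$ gives the vertex $1$.
\end{enumerate}
\end{Proposition}

Part (i) is tabulated in \cite[\S3.1]{ZZ}; the two semidihedral types with $\ell(B)=2$ are distinguished by the dimension $t+3+m$ of the centre. For the two semidihedral types one may take $c\in\{0,1\}$. We write $Q(2A)^t(c)$ for the quaternion algebra with quiver $2A$ in \cite[Def.~4.1]{EEKLS}.

A \emph{standard order for $B$} is an order $\Lambda$ derived equivalent to $B$, together with an identification of $A=k\otimes\Lambda$ with a standard algebra as in Proposition~\ref{prop:EH}(i) and lifts of the idempotents $e_i$. Standard orders exist by (T1).

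\section{The trace lattice of a standard order}\label{sec:lattice}

Let $\Lambda$ be a standard order for $B$, and put $I=\Irr(\Lambda)$ and $L=L(\Lambda)$.

\begin{Lemma}\label{lem:dec}
The set $I$ consists of characters $\chi_1,\dots,\chi_4$, of $t-1$ characters $\theta$, and of $m$ characters $\psi$, with the following rows in the decomposition matrix:
\[
\begin{array}{c|cccccc}
&\chi_1&\chi_2&\chi_3&\chi_4&\theta&\psi\\ \hline
\ell(B)=2&(1,0)&(1,0)&(1,1)&(1,1)&(0,1)&(2,1)\\
\ell(B)=3&(1,0,0)&(0,1,0)&(0,0,1)&(1,1,1)&(0,1,1)&(1,1,0),\ (1,0,1)
\end{array}
\]
For $\ell(B)=3$ there is one $\psi$ for each $i\in\{2,3\}$ with $w_{1i}=2$, and its non-zero entries are at $1$ and $i$.
\end{Lemma}

\begin{proof}
There are $t+3+m$ rows, all non-zero and non-negative, and the Gram matrix of the columns is the Cartan matrix $(c_{ij})$ of $A$.

Let $\ell(B)=2$, so that $c_{11}=t+1+m$. If $p_0$ has $N$ non-zero entries, then the corresponding $N$ rows contribute at most $N-2$ to $c_{11}$. Since $c_{01}>0$, we have $N\geq3$. If $m=0$, then $c_{00}=4$, so these entries are $1,1,1,1$. If $m=1$, then $c_{00}=8$ and $e_0\Lambda e_0$ is not commutative, so they are $2,1,1,1,1$. In both cases the value $c_{01}=2+2m$ and the bound $N-2$ force the stated rows.

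Let $\ell(B)=3$. By (K1), Lemma~\ref{lem:lattice}(iv) and Nakayama's lemma, $e_i\Lambda e_i=Z(\Lambda)e_i$ is commutative. So all entries are $0$ or $1$. If $N$ rows equal $(1,1,1)$, then by (K1) there are $w_{ij}-N$ rows with support $\{i,j\}$ and $N$ rows with support $\{i\}$. The total is $t+2+m+N$, so $N=1$.
\end{proof}

Let $\CR$ be the set of the $t-1$ irreducible characters of $P$ of degree $2$, and let $\lambda_0$ be the character of $C$ of order $2$. Put
\[
(\xi_+,\xi_-)=\begin{cases}(\chi_3-\chi_1,\ \chi_4-\chi_2)&\text{if }\ell(B)=2,\\(\chi_4-\chi_1,\ \chi_2+\chi_3)&\text{if }\ell(B)=3.\end{cases}
\]
Given a labelling $\theta_\rho$, $\rho\in\CR$, of the characters $\theta$, define
\[
v(u)=\xi_++\lambda_0(u)\xi_-+\sum_{\rho\in\CR}\rho(u)\theta_\rho\quad(u\in C),\qquad
v_\psi=\chi_i+\chi_4-\psi+\sum_{\rho\in\CR}\tfrac12\rho(z)\theta_\rho .
\]
In $v_\psi$ we take $i=3$ if $\ell(B)=2$, and $i$ as in Lemma~\ref{lem:dec} otherwise. For $\ell(B)=2$, put also $h=\chi_1-\chi_2+\chi_3-\chi_4$.

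The next result is a form of the computations of Brauer and Olsson, and of the isotypies of Cabanes and Picaronny \cite{CP}. We prove it because we need it relative to the decomposition matrix of $\Lambda$, and together with $\Phi$.

\begin{Proposition}\label{prop:L}
The characters in Lemma~\ref{lem:dec} can be labelled so that the following vectors form an $\CO$-basis of $L$: the $p_i$; the $v(u)$, for $u$ running over the $P$-classes in $Y$; $v(z)$ and the $v_\psi$; and $h$, if $\ell(B)=2$. In the last case $\Phi(h)=p_0$ if $y^2=1$, and $\Phi(h)=v(z)$ if $y^2=z$.
\end{Proposition}

\begin{proof}
We transport the generalised decomposition matrix of $B$ to $\Lambda$ by Lemma~\ref{lem:lattice}. Inverting the Cartan matrix shows that the projections of $\theta$ and $\psi$ onto the span of the $p_i$ have squared lengths $1/t$ and $1/2$. By (L1) and (L3), the characters corresponding to those of height zero are therefore $\chi_1,\dots,\chi_4$.

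\emph{Step 1: the columns $d^u$, $u\in Y$.} We claim that, for a suitable labelling, these are the vectors $v(u)$, $u\in Y$, up to signs and order. If $t=2$, then $d^x$ is an integral vector of squared length $4$ with odd entries at $\chi_1,\dots,\chi_4$. Orthogonality to the $p_i$ then gives the claim. So let $t\geq4$.

Put $u_0=x^{t/2}$ and $H=C_G(u_0)$. The block $b_{u_0}$ of $H$ is nilpotent with cyclic defect group $C$. By \cite{Pu} its characters can be labelled $\chi_\lambda$, $\lambda\in\Irr(C)$, so that their generalised decomposition numbers at $u\in C$ are $\varepsilon_u\lambda(u)$, with signs $\varepsilon_u$ depending only on $\langle u\rangle$. For a class function $F$ on $P$ supported on $Y$, put
\[
\iota(F)=\frac1{2t}\sum_u\varepsilon_uF(u)\overline{d^u},
\]
where $u$ runs over the $P$-classes in $Y$. By orthogonality, $\iota$ is an isometry onto the span of the $d^u$, and $d^u$ is the unique vector in this span such that
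\begin{equation}\label{eq:du}
\sum_\chi\iota(F)_\chi d^u_\chi=\varepsilon_uF(u)\qquad\text{for all }F.
\end{equation}
Let $X$ be the lattice generated by the characters $\Ind_C^P(\lambda-\mu)$ with $\lambda(z)=\mu(z)$. It spans the class functions supported on $Y$. Since $C_G(u)\leq H$ for $u\in Y$, the orthogonality relations for $H$ show that the entry of $\iota(\Ind_C^P(\lambda-\mu))$ at $\chi\in\Irr(B)$ is $(\chi_\lambda-\chi_\mu,\Res^G_H\chi)$. Hence $\iota(X)$ lies in the lattice $D^\perp$ of vectors in $\ZZ^I$ orthogonal to all $p_i$.

Call $\rho\in\CR$ \emph{even} if $\rho(z)=2$ and \emph{odd} otherwise. There are $t/2-1$ even and $t/2$ odd characters. Fix an even $\rho_*$, and put $\rho_+=\Ind_C^P1$, $\rho_-=\Ind_C^P\lambda_0$ and $F_\pm=\rho_\pm-\rho_*$. Then $X$ is generated by $F_+$, $F_-$ and the \emph{roots} $\rho-\rho'$, where $\rho\neq\rho'$ have the same parity. The $F_\pm$ have squared length $3$ and inner product $1$.

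Lemma~\ref{lem:dec} gives the short vectors of $D^\perp$. Those of squared length $2$ are the $\theta-\theta'$ and, if $\ell(B)=2$, also $\pm(\chi_1-\chi_2)$ and $\pm(\chi_3-\chi_4)$. Each vector of squared length $3$ involves exactly two of the $\chi_i$ and one $\theta$ or $\psi$; if $\ell(B)=2$, it involves one of $\chi_1,\chi_2$ and one of $\chi_3,\chi_4$.

Every root is mapped to some $\theta-\theta'$. Indeed, an odd root is orthogonal to $F_+$, whereas $\chi_1-\chi_2$ and $\chi_3-\chi_4$ are not orthogonal to $\iota(F_+)$ when $\ell(B)=2$. An even root exists only if $t\geq8$, and then has inner product $1$ with another root. But $\chi_1-\chi_2$ and $\chi_3-\chi_4$ have even inner product with every vector of squared length $2$ in $D^\perp$.

By (L3), each $\chi_i$ occurs in some element of $\iota(X)$, and so in $\iota(F_+)$ or $\iota(F_-)$. These two vectors therefore involve disjoint pairs of the $\chi_i$. As their inner product is $1$, they share their third character, with the same sign. The projection of this character onto their span has squared length $1/2$. So it is not a $\psi$: the projection of $\psi$ onto the span of the $p_i$ also has squared length $1/2$, and nothing would be left for the columns belonging to $z$, contrary to (L3).

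After changing the sign of all $\varepsilon_u$ if necessary, and relabelling characters with equal rows, we thus have
\[
\{\iota(F_+),\iota(F_-)\}=\{\xi_+-\theta_*,\ \xi_--\theta_*\}
\]
for one character $\theta_*$. Taking inner products with the even roots labels $t/2-1$ of the $\theta$ so that $\{\iota(\rho_+-\rho),\iota(\rho_--\rho)\}=\{\xi_+-\theta_\rho,\xi_--\theta_\rho\}$ for all even $\rho$. Replacing $\varepsilon_u$ by $\lambda_0(u)\varepsilon_u$ composes $\iota$ with multiplication by a linear character of $P$, and this interchanges $\rho_+$ and $\rho_-$. So we may assume that $\iota(\rho_\pm-\rho)=\xi_\pm-\theta_\rho$ for all even $\rho$.

The images of the odd roots are orthogonal to these vectors, so they involve only the other $t/2$ characters $\theta$. Comparing inner products, we can label those so that $\iota(\rho-\rho')=\delta(\theta_\rho-\theta_{\rho'})$ for all odd $\rho,\rho'$ and one sign $\delta$.

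For $u\in Y$ we have $1+\lambda_0(u)+\sum_{\rho\text{ even}}\rho(u)=0=\sum_{\rho\text{ odd}}\rho(u)$, so $v(u)$ lies in the span of $\iota(X)$. Now \eqref{eq:du} gives $d^u=\varepsilon_uv(u)$ if $\delta=1$, and $d^u=\varepsilon_uv(uz)$ if $\delta=-1$. Since $u\mapsto uz$ permutes $Y$, the claim follows.

\emph{Step 2: the column $d^y$.} As $y$ has order at most $4$ and is conjugate in $P$ to its inverse, $d^y$ is integral. It has squared length $4$, and odd entries at $\chi_1,\dots,\chi_4$. It is orthogonal to $p_0$, $p_1$ and $v(x)$. Hence $d^y=\pm h$.

\emph{Step 3: the columns belonging to $z$.} These are integral. They span a sublattice of finite index in the lattice $M$ of integral vectors orthogonal to all the other columns, and $M$ has rank $1+m$. We have $v(z),v_\psi\in M$. This is checked directly, using $\sum_\rho\rho(z)=-2$ and $1+\lambda_0(u)+\sum_\rho\rho(uz)=0$ for $u\in Y$. The entries at $\chi_1$ and at the $\psi$ show that these $1+m$ vectors span a pure sublattice of $\ZZ^I$, so they form a basis of $M$.

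The vector $v(z)$ has squared length $4t$. The vectors $v_\psi-\frac12v(z)$ have squared length $2$, and are orthogonal to $v(z)$ and to each other. So $M$ has determinant $2^m\cdot4t$. By (L2), the columns belonging to $z$ span all of $M$. Lemma~\ref{lem:square} now gives the basis of $L$.

\emph{Step 4: the squaring map.} By Lemma~\ref{lem:square}, $\Phi(h)$ is represented by a vector congruent to $h$ modulo $2\ZZ^I$ which lies in $\ZZ p_0+\ZZ p_1$ if $y^2=1$, and in $M$ if $y^2=z$. Both lattices are pure in $\ZZ^I$, so this determines $\Phi(h)$. Finally, $p_0\equiv h\equiv v(z)$ modulo $2\ZZ^I$.
\end{proof}

\section{Uniqueness of standard orders}\label{sec:unique}

\begin{Theorem}\label{thm:unique}
Let $\Lambda$ and $\Lambda'$ be standard orders for blocks $B$ and $B'$ with isomorphic fusion systems. Then there is an isomorphism of $\CO$-algebras $\Lambda\to\Lambda'$ which maps each $e_i$ to the idempotent of $\Lambda'$ with the same label.
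\end{Theorem}

The proof occupies this section. We identify $\Irr(\Lambda)$ with $\Irr(\Lambda')$ using the labellings of Proposition~\ref{prop:L}. The two orders then have the same decomposition matrix and the same lattice $L$. By Lemma~\ref{lem:lattice}(iv) they also have the same centre $Z$. The characters $\chi_i$ and $\psi$ take values in $\CO$, by the basis of $L$. We use the same letters for the generators of $A$ and for chosen lifts to $\Lambda$, and primes for the corresponding objects of $\Lambda'$. The idempotents $e_i$ are always included among the generators when we apply Lemma~\ref{lem:words}.

\subsection{Three simple modules}

By (K1), $e_i\Lambda e_j=Za_{ij}$ and $e_i\Lambda e_i=Ze_i$. Let $I_{ij}$ be the set of characters at which both $p_i$ and $p_j$ are non-zero. The vector $q_{ij}=\tr(a_{ij}a_{ji})$ has support $I_{ij}$.

We claim that $Zq_{ij}$ is the set of all vectors in $L$ supported on $I_{ij}$. Such a vector is $\zeta q_{ij}$ with $\zeta\in K\otimes Z$. Then $s(\zeta a_{ij}\cdot Za_{ji})\subseteq s(L)\subseteq\CO$, so $\zeta a_{ij}\in Za_{ij}$ by duality. This proves the claim. As $Z$ is local, we may multiply the $a'_{ij}$, $i<j$, by units of $Z$ to arrange that $q'_{ij}=q_{ij}$.

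Put $\tau=\chi_4(a_{12}a_{23}a_{31})$ and $\tau^*=\chi_4(a_{13}a_{32}a_{21})$. The two cycles are supported on $\chi_4$, and $\tau\tau^*$ is the product of the entries of $q_{12},q_{13},q_{23}$ at $\chi_4$. Let $\nu=\sigma_{\chi_4}^{-1}$. By duality, the elements of $e_1\Lambda e_1$ supported on $\chi_4$ have traces $\CO\nu\chi_4$. Since $s(L)\subseteq\CO$, this is also $L\cap K\chi_4$, so $\CO\nu$ depends only on $L$. Thus $\tau$ lies in $\CO^\times\nu$ if the first cycle is non-zero in $A$, and in $2\CO\nu$ otherwise. The same holds for $\tau^*$, and in $\Lambda'$.

We show that $\tau/\tau'$ is a unit. If $m>0$, then by (K2) one of the cycles is non-zero in both standard algebras, which are equal. The assertion follows, since $\tau\tau^*=\tau'\tau'^*$. If $m=0$, then $\tau,\tau^*\in2\CO\nu$. Also $I_{12}=I_{13}=\{\chi_4\}$, so $q_{12}$ and $q_{13}$ generate $\CO\nu\chi_4$. The vector $v(x)+p_1+p_2+p_3$ is supported on $I_{23}$ and has entry $4$ at $\chi_4$, so the entry of $q_{23}$ at $\chi_4$ divides $4$. Hence $\tau\tau^*$ divides $4\nu^2$, and $\tau\in2\CO^\times\nu$. Likewise $\tau'\in2\CO^\times\nu$.

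Multiplying $a'_{12}$ by $\tau/\tau'$ and $a'_{21}$ by its inverse, we obtain $\tau'=\tau$ and $\tau'^*=\tau^*$. The traces of all words are determined by the $p_i$, the $q_{ij}$, $\tau$ and $\tau^*$. So Lemma~\ref{lem:words} applies.

\subsection{Two simple modules}\label{sub:two}

Put $R=\tr(e_1\Lambda e_1)$, a ring isomorphic to $e_1\Lambda e_1$, and $J=\tr(e_0\Lambda e_1\Lambda e_0)\subseteq R$. The characters $\chi_1,\chi_2$ are independent on $e_0\Lambda e_0$, and they vanish on $\Lambda e_1\Lambda$. So the basis of $e_0Ae_0$ gives
\begin{equation}\label{eq:sum}
e_0\Lambda e_0=\CO e_0\oplus\CO\alpha\oplus e_0\Lambda e_1\Lambda e_0,\qquad L=\CO p_0\oplus\CO\tr(\alpha)\oplus R .
\end{equation}
Hence $R$ is the set of vectors in $L$ vanishing at $\chi_1$ and $\chi_2$. In particular $R=R'$.

By Proposition~\ref{prop:L}, the linear form $r\mapsto r_{\chi_1}-r_{\chi_2}$ maps $L$ onto $2\CO$. Call $r\in L$ \emph{admissible} if $r_{\chi_1}-r_{\chi_2}\in2\CO^\times$, and call an element of $e_0\Lambda e_0$ admissible if its trace is. By \eqref{eq:sum}, this means that its coefficient at $\alpha$ is a unit.

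The vector $h$ is admissible, so $L=\CO p_0+\CO h+R$. For both orders, $\Phi$ fixes $p_0$ and is coordinatewise squaring on $R$. By Proposition~\ref{prop:L}, the value $\Phi(h)$ depends only on the fusion system. Therefore
\begin{equation}\label{eq:Phi}
\Phi=\Phi'.
\end{equation}

\subsubsection*{The case $m=0$}
Put $E=\tr(e_0\Lambda e_0)$, a local ring isomorphic to $e_0\Lambda e_0$. We show that $E'\subseteq E$.

Let $r'\in E'$ be admissible. By \eqref{eq:sum} we can write $r'=r+g$ with $r\in E$ admissible and $g\in R$. By \eqref{eq:Phi},
\[
(r+g)^2\equiv\Phi'(r')=\Phi(r)+\Phi(g)\equiv r^2+g^2\pmod{2L},
\]
so $rg\in L$. Also $p_0g=g\in L$ and $Jg\subseteq R$. Since $E=\CO p_0+\CO r+J$, it follows that $s(gE)\subseteq\CO$. As $g$ is supported on $\chi_1,\dots,\chi_4$ and $E$ is self-dual, we get $g\in E$. The admissible vectors span $E'$, so $E'\subseteq E$. By symmetry, $E'=E$.

Now $J=E\tr(\kappa)$ is the set of vectors in $E$ vanishing at $\chi_1$ and $\chi_2$. Hence $E\tr(\kappa)=E\tr(\kappa')$. After multiplying $\beta'$ by a unit of $e_0\Lambda'e_0$, we have $\tr(\kappa')=\tr(\kappa)$. Lemma~\ref{lem:words} applies to the generators $\beta$, $\gamma$ and all elements of $e_0\Lambda e_0\cong E$ and $e_1\Lambda e_1\cong R$.

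\subsubsection*{The case $m=1$}
The central element $\eta+\alpha\kappa\alpha$ of $A$ lifts to $Z$. So $\Lambda$ is generated over $Z$ by $e_0,e_1,\alpha,\beta,\gamma$. This remains true if $\alpha$ is replaced by any admissible element, and $\beta$ by $f\beta$ with $f$ a unit of $e_0\Lambda e_0$. We modify the generators of $\Lambda'$ in this way, in three steps.

\emph{Step 1: the trace of $\kappa$.} The elements $\gamma\beta$, $\gamma\alpha\beta$ and $(\gamma\alpha\beta)^2$ have traces in $J$ and are linearly independent in $e_1Ae_1$. So their traces span a pure sublattice of $R$ of rank $3$. This sublattice must be the set of all vectors in $L$ supported on $\{\chi_3,\chi_4,\psi\}$, which contains $J$. Hence it equals $J$, and $J=J'$.

In $J/2J\subseteq e_1Ae_1$ we have
\[
\bigl(b_1\gamma\beta+b_2\gamma\alpha\beta+b_3(\gamma\alpha\beta)^2\bigr)^2=b_2^2(\gamma\alpha\beta)^2 .
\]
So the class of $\tr(\kappa)$ has square zero and is not the square of an element of $J/2J$. These two properties depend only on $J$. Write
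\[
\tr(\kappa)=b_1\tr(\kappa')+b_2\tr(\alpha'\kappa')+b_3\tr((\alpha'\kappa')^2).
\]
The same formula in $\Lambda'$ shows that $b_2\in2\CO$, and then that $b_1$ is a unit. Replacing $\beta'$ by $(b_1e_0+b_2\alpha'+b_3\alpha'\kappa'\alpha')\beta'$, we obtain $\tr(\kappa')=\tr(\kappa)$.

\emph{Step 2: the trace of $\alpha$.} By \eqref{eq:sum} and the description of $J$, the lattice $\tr(e_0\Lambda'e_0)$ consists of all vectors in $L$ vanishing at every $\theta$. We may therefore replace $\alpha'$ by an admissible element with $\tr(\alpha')=\tr(\alpha)$. Corresponding words now have the same value at every character except possibly $\psi$.

\emph{Step 3: the character $\psi$.} Let $\sigma$ be the coefficient of $\psi$ in the symmetrising form of $\Lambda'$. The $\psi$-entry of a vector of $L$ supported on $\psi$ lies in $\sigma^{-1}\CO$.

The image of $e_0\Lambda'e_0$ in the representation affording $\psi$ is an $\CO$-algebra of $2\times2$ matrices, of rank $4$. It is generated by $\alpha'$ and $\kappa'$, and all traces and determinants lie in $\CO$. By the Cayley--Hamilton theorem it is spanned by $1,\alpha',\kappa',\alpha'\kappa'$, so these form a basis. Since $e_0\Lambda'e_0$ is self-dual, every $\CO$-valued linear form on this image is $a\mapsto\sigma\psi(ga)$ for some $g\in e_0\Lambda'e_0$ supported on $\psi$. Consequently we can find such a $g$ with $\tr(g)=0$ and with any prescribed values $\sigma\psi(g\alpha')$ and $\sigma\psi(g\kappa')$ in $\CO$. Adding $g$ to $\alpha'$ does not change $\tr(\alpha')$.

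The vector $\tr(\alpha\kappa)-\tr(\alpha'\kappa')\in L$ is supported on $\psi$. So by adding a suitable $g$ to $\alpha'$ we can arrange that $\psi(\alpha'\kappa')=\psi(\alpha\kappa)$.

For the new $\alpha'$, choose $g$ with $\tr(g)=0$, $\psi(g\kappa')=0$ and $\sigma\psi(g\alpha')=1$. By \eqref{eq:Phi}, the vector $\tr(\alpha^2)-\tr(\alpha'^2)$ lies in $2L$. So does $\tr(g^2)$, because $\tr(g)=0$. Both are supported on $\psi$. Hence the equation $\psi((\alpha'+\lambda g)^2)=\psi(\alpha^2)$, which reads
\[
\tfrac12\sigma\psi(g^2)\,\lambda^2+\lambda=\tfrac12\sigma\bigl(\psi(\alpha^2)-\psi(\alpha'^2)\bigr),
\]
has coefficients in $\CO$. Its reduction has a simple root in $k$, so by Hensel's lemma it has a solution $\lambda\in\CO$. Replace $\alpha'$ by $\alpha'+\lambda g$.

Now $\psi$ takes the same values on $\alpha,\kappa,\alpha\kappa,\alpha^2$ as on their counterparts in $\Lambda'$. Both $\kappa$ and $\kappa'$ have determinant zero as $2\times2$ matrices, since they factor through the vertex $1$. These data determine the trace of every word in the two matrices. Every closed path of positive length in $\alpha,\beta,\gamma$ is a cyclic rotation of such a word. Lemma~\ref{lem:words} now completes the proof of Theorem~\ref{thm:unique}.\qed

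\section{Socle scalars}\label{sec:scalars}

\begin{Proposition}\label{prop:scalars}
Let $\Lambda$ be a standard order for $B$, with reduction $A$. If $A=SD(2B)_2^{2,t}(c)$, then $c=0$. If $A=SD(2B)_1^{1,t}(c)$ or $A=Q(2B)_1^{2,t}(c)$, then $c\neq0$.
\end{Proposition}

\begin{proof}
Suppose first that $A=SD(2B)_1^{1,t}(0)$. By \eqref{eq:sum} we have $h=b_0p_0+b_1\tr(\alpha)+r$ with $b_0\equiv1\pmod2$, where $r\in R$ is supported on $\{\chi_3,\chi_4\}$. Such vectors form a pure ideal of $R$ of rank $2$, whose image in $k[\eta]/(\eta^{t+1})$ must be $(\eta^{t-1})$. As $t\geq4$, we get $r^2\in2R$. In $A$ we have $\alpha^2=\beta\gamma$ and $\gamma\beta=0$, so $\tr(\alpha^2)\in2L$. Thus $\Phi(h)=p_0$. But $P$ is semidihedral and $m=0$, so $y$ has order $4$ and $\Phi(h)=v(z)$. This is impossible, as $p_0$ and $v(z)$ are distinct members of a basis of $L$.

Now let $m=1$. By Theorem~\ref{thm:unique} we may replace $B$ by any block with the same fusion system. Take the principal block of $G=\GL_2(q)$ in the semidihedral case, and of $G=2.\PGL_2(q)$ in the quaternion case, where $(q+1)_2=t$. Its basic algebra is standard, with the trivial module at the vertex $0$ (see the tables in \cite{Er90}). So we may identify it with $A$. The characters $\chi_1,\chi_2$ are then the two linear characters in the block.

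A Borel subgroup of $G$ has the form $U\rtimes S$ with $|U|$ odd and $|S|=4$. Let $e=|U|^{-1}\sum_{u\in U}u$. By the Bruhat decomposition, $e\CO Ge$ has rank $8$. Since $e\CO G$ has the projective cover of the trivial module as a summand, we may take $e_0=e$.

Choose $g\in S$ on which $\chi_1$ and $\chi_2$ differ, with $g=\mathrm{diag}(1,-1)$ in the semidihedral case. Then $g^2=1$ in the semidihedral case and $g^2=z$ in the quaternion case. The element $e(1-g)$ is admissible. Its image $a\in A$ lies in the radical and satisfies $a^2=e(1+g^2)$. Write
\[
a=\lambda\alpha+\mu\kappa+\nu_1\alpha\kappa+\nu_2\kappa\alpha+(\text{longer basis elements}),\qquad\lambda\neq0,
\]
and put $\nu=\nu_1+\nu_2$. The relations give
\begin{equation}\label{eq:asq}
a^2=\lambda^2\alpha^2+\lambda\mu(\alpha\kappa+\kappa\alpha)+\lambda\nu\,\alpha\kappa\alpha+\mu\nu\,\kappa\alpha\kappa+\nu^2(\alpha\kappa)^2 .
\end{equation}
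In the semidihedral case $a^2=0$. This forces $\mu=\nu=0$ and then $c=0$.

In the quaternion case $a^2=\zeta e_0$, where $\zeta=1+z$ is central and $\zeta^2=0$. Since $t\geq4$, the equation $(\zeta e_1)^2=0$ shows that $\eta$ has coefficient zero in $\zeta e_1$. So $\beta\zeta$ is a multiple of $\kappa\alpha\beta$. On the other hand, \eqref{eq:asq} gives $\zeta\beta=\lambda\mu\,\kappa\alpha\beta+\lambda\nu\,\alpha\kappa\alpha\beta$. Hence $\nu=0$. As $\kappa\alpha\kappa$ is a commutator, $a^2$ is congruent to $\lambda^2c(\alpha\kappa)^2$ modulo commutators. The usual symmetrising form of $kG$ vanishes on commutators and takes the value $1$ on $e(1+z)$. Therefore $c\neq0$.
\end{proof}

\begin{Proposition}\label{prop:2A}
No block with quaternion defect groups of order $4t$ is Morita equivalent over $k$ to $Q(2A)^t(0)$.
\end{Proposition}

\begin{proof}
This algebra has the relations
\[
\gamma\beta\gamma=(\gamma\alpha\beta)^{t-1}\gamma\alpha,\quad \beta\gamma\beta=(\alpha\beta\gamma)^{t-1}\alpha\beta,\quad \alpha^2=(\beta\gamma\alpha)^{t-1}\beta\gamma,\quad\alpha^2\beta=0 .
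\]
Let $\omega\in k$ be a root of unity of order $5t/2-3\geq7$. Then $\alpha\mapsto\omega\alpha$, $\beta\mapsto\omega^{3/2}\beta$, $\gamma\mapsto\gamma$ defines an automorphism. It multiplies the central socle element $\alpha^3$ by $\omega^3\neq1$.

Suppose that the algebra is the basic algebra of a block. The automorphism fixes the vertices, so it fixes both summands of the mutation in Proposition~\ref{prop:EH}(ii) up to isomorphism. It therefore induces an automorphism of the standard algebra $Q(2B)_1^{2,t}(c)$ which fixes the vertices and has an eigenvalue other than $1$ on the centre. Here $c\neq0$, by Proposition~\ref{prop:scalars}.

Let $\bar a,\bar b,\bar g,\bar e$ be the scalars by which this automorphism multiplies $\alpha,\beta,\gamma,\eta$ modulo the square of the radical. The proof of \cite[Prop.~4.4]{EEKLS} shows that $c=\bar ac$, $\bar a=(\bar b\bar g)^2$ and $\bar e=\bar a^2\bar b\bar g$. So $\bar a=\bar b\bar g=\bar e=1$. Up to an inner automorphism, our automorphism is then unipotent. This contradicts its action on the centre.
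\end{proof}

\section{Proofs of the main results.}\label{sec:proofs}

We index the summands of a basic progenerator by the vertex set of the standard algebra. A mutation keeps this indexing, so one sequence of mutations can be applied over different algebras.

\begin{Lemma}\label{lem:mutation}
Let $B,B'$ be blocks as in Section~\ref{sec:background} with isomorphic fusion systems, and let $V,V'$ be basic progenerators of $kB,kB'$. Suppose that $\mu$ is a sequence of mutations such that the endomorphism algebras of $\mu(V)$ and $\mu(V')$, with the given indexing, are standard algebras as in Proposition~\ref{prop:EH}(i). Then $B$ and $B'$ are Morita equivalent.
\end{Lemma}

\begin{proof}
By (T1), the two complexes lift and give standard orders $\Lambda,\Lambda'$, with reductions $A,A'$. Derived equivalences commute with mutation. So the basic order of $B$ is the endomorphism ring of a lift to $\Lambda$ of $\mu^{-1}(A)$, and similarly for $B'$. The isomorphism of Theorem~\ref{thm:unique} preserves the labels, and hence carries $\mu^{-1}(A)$ to $\mu^{-1}(A')$. By the uniqueness in (T1), it carries one lift to the other.
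\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
A derived equivalence over $\CO$ reduces to one over $k$. A derived equivalence over $k$ preserves the dihedral, semidihedral or quaternion type \cite[Prop.~2.1]{ZZ}. It also preserves $\ell(B)$, the dimension of the centre, and the largest elementary divisor $|P|$ of the Cartan matrix. These invariants determine the fusion system. Thus in all three parts we may assume that $B$ and $B'$ have isomorphic fusion systems.

Nilpotent blocks are Morita equivalent to $\CO P$ by \cite{Pu}, and for Klein four defect groups the theorem is contained in \cite{Li94}. In the remaining cases, Theorem~\ref{thm:unique} shows that $B$ and $B'$ are derived equivalent to the same order. This proves (i).

If $kB$ and $kB'$ are Morita equivalent, then by Proposition~\ref{prop:EH}(i) and (T2) the same sequence of mutations leads from both to a standard algebra. Lemma~\ref{lem:mutation} gives (ii).

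Let $\ell(B)=2$. The off-diagonal Cartan invariant of a standard algebra is $2+2m<2t$. So if the Cartan matrices agree, then $B$ and $B'$ fall under the same case of Proposition~\ref{prop:EH}(ii). Lemma~\ref{lem:mutation} applies, with $\mu$ empty or a single mutation, and gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MF}]
Let $B'$ be the twist of $B$ by the Frobenius automorphism of $W(k)$. It has the same fusion system as $B$. Nilpotent blocks and blocks with Klein four defect groups are Morita equivalent to principal blocks, so we may exclude them. The twist of a standard algebra is standard with the same labels. Hence a sequence of mutations leading from $kB$ to a standard algebra does the same for $kB'$. By Lemma~\ref{lem:mutation}, $B$ and $B'$ are Morita equivalent.

For a fixed defect group there is one Morita equivalence class with $\ell(B)=1$. By Theorem~\ref{Main}(iii) and Proposition~\ref{prop:EH}(ii), there are at most two with $\ell(B)=2$ for each fusion system. Erdmann's list for $\ell(B)=3$ is finite, so Theorem~\ref{Main}(ii) gives finitely many classes in that case too.
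\end{proof}

\begin{proof}[Proof of Corollary~\ref{List}]
If $\ell(B)=1$, then $B$ is nilpotent and we are in case (1). If $\ell(B)=3$, then by \cite{Er90} and \cite{Mac} the algebra $kB$ is Morita equivalent to the principal block of a group in (2), (3) or (6); see \cite[Prop.~3.1, Rem.~10.1]{EEKLS}. Theorem~\ref{Main}(ii) lifts this equivalence to $\CO$.

If $\ell(B)=2$, then $n\geq4$ and the fusion system is unique up to isomorphism. The Cartan matrix is
\[
\begin{pmatrix}4t&2t\\2t&t+2\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}8&4\\4&t+2\end{pmatrix}.
\]
These are twice the Cartan matrices of the principal blocks of $\PGL_2(q)$, for $q$ as in (4) and (5) respectively. So they are the Cartan matrices of the principal blocks of the double covers, and Theorem~\ref{Main}(iii) applies. The blocks in the list have pairwise different Cartan matrices.
\end{proof}

In particular, \cite[Rem.~10.1]{EEKLS} now places the exceptional blocks of \cite[Thm.~1.3]{EEKLS}. Those of $2.\Aut(J_2)$ and $2.S_7$, and the faithful ones of $6.\mathrm{B}_3(3)$, are Morita equivalent over $\CO$ to the principal block of $2.\PGL_2(5)$. Those of $6.A_7$ and $2.\mathrm{B}_3(3)$ are Morita equivalent to the principal block of $2.\PGL_2(3)$.

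\begin{proof}[Proof of Theorem~\ref{Scalars}]
Part (ii) follows from Propositions~\ref{prop:EH} and \ref{prop:scalars}, together with (T1). In part (i), the Morita--Frobenius number is $1$ by Corollary~\ref{MF}. By \cite[Cor.~4.6]{EEKLS}, whose proof is a computation with the relations, we may therefore take $c\in\{0,1\}$. Propositions~\ref{prop:scalars} and \ref{prop:2A} exclude $c=0$.
\end{proof}

\end{document}
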